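\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\bc}{{\bf c}}
\newcommand{\D}{{\sf D}}
\newcommand{\M}{{\sf M}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Voros coefficients and connection formulas\\
for the general solutions of the Painlev\'e equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish the exact WKB analysis of the 2-parameter (instanton-type) formal solutions of all Painlev\'e equations with a large parameter. These solutions are Borel summable in every Stokes region, and their sums are general solutions. In a canonical normalization, the connection formula on a Stokes curve depends only on whether the curve emanates from a simple turning point or from a simple-pole. For the third Painlev\'e equation we compute the Voros coefficients of the 2-parameter solutions in terms of Bernoulli polynomials. We deduce connection formulas for the parametric Stokes phenomena, including one for the inside of a loop-type Stokes curve.

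\medskip
{\it Key Words}: Painlev\'e equations, exact WKB analysis, instanton-type solutions, Voros coefficients, parametric Stokes phenomena.
\end{abstract}

\section{Introduction}

The subject of this article is the Painlev\'e equations with a large parameter $\eta$,
\[
(P_J):\quad \frac{d^2\lambda}{dt^2}=\frac{g_\lambda}{2g}\Bigl(\frac{d\lambda}{dt}\Bigr)^2+\frac{g_t}{g}\frac{d\lambda}{dt}+\eta^2F\qquad(J={\rm I},\dots,{\rm VI}),
\]
where $g(\lambda,t)$ and $F(\lambda,t,\bc)$ are listed in Section \ref{sec:geom} and the parameters $\bc$ are generic. We consider the {\it 2-parameter solutions}
\begin{equation}\label{eq:2par}
\lambda(t,\eta;\alpha,\beta)=\sum_{j,k\ge0}\eta^{-(j+k)/2}\alpha^j\beta^k\,\lambda^{(j,k)}(t,\eta)\,e^{(j-k)\hat\Phi(t,\nu,\eta)},\qquad \nu=\alpha\beta .
\end{equation}
Here $\lambda^{(j,k)}$ and $\hat\Phi=\eta\phi(t)+\cdots$ are formal series in $\eta^{-1}$. Aoki, Kawai and Takei \cite{AKT,T1} introduced these solutions as the nonlinear counterpart of WKB solutions. For a linear equation the exact WKB method has three ingredients: Borel summability, a connection formula on Stokes curves, and Voros coefficients. Our aim is to provide all three for \eqref{eq:2par}.

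The series \eqref{eq:2par} contains exponentials of both signs, and its analytic meaning has been a basic problem of the theory from the beginning. The summability of the 0-parameter solution $\lambda^{(0,0)}$ is proved in \cite{KK,Ni,ALM}, and the recent paper \cite{ALM} lists the summability and the Stokes transformations of 2-parameter solutions as open. For fixed $\eta$, analytic normal forms near a fixed singular point are known (\cite{Ta,Bi,Kl}). Takei \cite{T2} obtained a connection formula for $(P_{\rm I})$ by formal computation (see also \cite{SV,IM}). The formal reductions in \cite{KT,TW} suggest that $(P_{\rm I})$ and $(P_{\rm III'})_{D_8}$ govern the Stokes curves of all $(P_J)$. Our first result is the following (Theorems \ref{thm:sum} and \ref{thm:conn}).

\begin{theo}
(i) For every $(P_J)$, the coefficients of \eqref{eq:2par} are Borel summable in each Stokes region. The resummed series converges to a general solution when $\eta^{-1/2}\alpha e^{\Phi}$ and $\eta^{-1/2}\beta e^{-\Phi}$ are smaller than a constant independent of $\eta$.

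\noindent(ii) Assume that the Stokes geometry does not degenerate. Let \eqref{eq:2par} be normalized at a simple turning point $\tau$, and consider a Stokes curve from $\tau$ on which $\phi>0$. The parameters $(\alpha,\beta)$ and $(\tilde\alpha,\tilde\beta)$ of one solution on the sides $\im\phi>0$ and $\im\phi<0$ satisfy exactly
\begin{equation}\label{eq:conn}
\frac{\tilde\alpha}{\Gamma(1+\tilde\nu)}=\frac{\alpha}{\Gamma(1+\nu)},\qquad
e^{2\pi i(\nu-\tilde\nu)}=1+\frac{i\sqrt{2\pi}\,\alpha}{\Gamma(1+\nu)}\qquad(\tilde\nu=\tilde\alpha\tilde\beta).
\end{equation}
On a Stokes curve from a simple-pole, the connection formula is exactly that of $(P_{\rm III'})_{D_8}$.
\end{theo}

The proof of (ii) has two parts. As $\eta\to\infty$, the connection map tends to that of $(P_{\rm I})$ or $(P_{\rm III'})_{D_8}$. The B\"acklund transformations make it periodic in $\eta\bc$, and a bounded periodic function on a sector of opening greater than $\pi$ is constant. Isomonodromic deformation enters only through Kapaev's formula for $(P_{\rm I})$.

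For $(P_{\rm III'})_{D_6}$, Iwaki \cite{Iw} computed the Voros coefficients of the 1-parameter solutions ($\beta=0$). Assuming summability, he derived formulas for the {\it parametric Stokes phenomena}, which occur when the Stokes geometry degenerates. He left open the case where $t$ lies inside a loop-type Stokes curve. We compute the Voros coefficients of the general solutions (Theorem \ref{thm:voros}) and obtain the following (Section \ref{sec:para}).

\medskip\noindent
{\bf Connection formulas for the parametric Stokes phenomena.} {\it For $(P_{\rm III'})_{D_6}$ the parameters jump by $(\alpha,\beta)\mapsto(\Xi\alpha,\Xi^{-1}\beta)$. Inside the triangle which appears when $c_\infty-c_0\in i{\mathbb R}_{>0}$, and inside the loop which appears when $c_0\in i{\mathbb R}_{>0}$, we have respectively
\[
\Xi=1+e^{\pi i(c_\infty-c_0)\eta+2\pi i\nu},\qquad
\Xi=\frac{1-e^{2\pi i(c_0\eta+\nu)}}{(1-e^{2\pi i(c_0\eta+2\nu)})^4}.
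\]}

The second formula refers to a modified summation. It differs from the Borel summation by terms whose exponential order tends to infinity as the loop closes. (For loops of linear equations, see \cite{AIT}.) We evaluate the Voros coefficients only for the third Painlev\'e equation; for the others they are determined by Definition \ref{def:norm}.

The plan is the following. Section \ref{sec:formal} describes the formal solutions and their normalization. The main theorems are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}. Section \ref{sec:para} treats the parametric Stokes phenomena. The computations which depend on $J$ are collected in the appendices.

\section{2-parameter solutions and Stokes geometry of $(P_J)$}\label{sec:formal}

\subsection{Stokes geometry}\label{sec:geom}

Put $\hbar=\eta^{-1}$. The functions $g$ and $F$ are as follows.
\[
\renewcommand{\arraystretch}{1.5}
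\begin{array}{c|c|l}
J&g&\qquad F\\ \hline
{\rm I}&1&6\lambda^2+t\\
{\rm II}&1&2\lambda^3+t\lambda+c\\
{\rm III'}\ (D_6)&2\lambda^2/t&(\lambda^3-c_\infty\lambda^2)/t^2+c_0/t-1/\lambda\\
{\rm III'}\ (D_7)&2\lambda^2/t&-2\lambda^2/t^2+c/t-1/\lambda\\
{\rm III'}\ (D_8)&2\lambda^2/t&\lambda^2/t^2-1/t\\
{\rm IV}&4\lambda&\frac32\lambda^3+4t\lambda^2+2(t^2-c_\infty)\lambda-2c_0^2/\lambda\\
{\rm V}&2\lambda(\lambda-1)^2/t&\frac{(\lambda-1)^2}{2t^2}\bigl(c_\infty^2\lambda-\frac{c_0^2}{\lambda}\bigr)+\frac{c_1\lambda}{t}-\frac{\lambda(\lambda+1)}{2(\lambda-1)}\\
{\rm VI}&\frac{2\lambda(\lambda-1)(\lambda-t)}{t(t-1)}&\frac{g}{4t(t-1)}\bigl[c_\infty^2-\frac{c_0^2t}{\lambda^2}+\frac{c_1^2(t-1)}{(\lambda-1)^2}-\frac{(c_t^2-\hbar^2)t(t-1)}{(\lambda-t)^2}\bigr]
\end{array}
\]
We write $\bc$ for the vector of parameters. We always assume that no nontrivial linear combination of its components with coefficients $0,\pm1$ vanishes. The equation $(P_J)$ is equivalent to
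\[
\hbar\frac{d\lambda}{dt}=H_\mu,\quad \hbar\frac{d\mu}{dt}=-H_\lambda,\qquad H=\tfrac12g\mu^2-V,\quad V_\lambda=F/g .
\]

At $\hbar=0$, define the algebraic function $\lambda_0(t)$ by $F/g=0$, and put
\[
\Delta=F_\lambda(\lambda_0,t),\qquad \omega=\sqrt\Delta,\qquad z=\phi(t)=\int^t\omega\,dt .
\]
We regard $t$ as a point of the Riemann surface of $\lambda_0$. Over the fixed singular points of $(P_J)$, the quadratic differential $\Delta\,dt^2$ has poles (Appendix \ref{app:asym}).

\begin{defi}
(i) A zero of $\Delta$ away from the fixed singular points is a {\it turning point}. It is {\it simple} if $F_t\neq0$ there. A pole of $\Delta\,dt^2$ is a {\it simple-pole} if its order is one, and an {\it end} otherwise.

\noindent(ii) A {\it trajectory} is a maximal curve on which $\im z$ is constant. It is a {\it Stokes curve} if it emanates from a turning point or a simple-pole. It is {\it regular} if it tends to ends in both directions. A {\it Stokes region} is a connected component of the union of the regular trajectories.
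\end{defi}

The Stokes geometry {\it degenerates} if some Stokes curve has both extremities at turning points or simple-poles. If it does not, every Stokes curve tends to an end and all other trajectories are regular (\cite{St}, \cite[\S3]{BS}). When we study a simple-pole of $(P_{\rm VI})$, we first move it to $t=0$ by a symmetry of the equation.

\subsection{2-parameter solutions}

Put $a=(g(\lambda_0,t)/\omega)^{1/2}$ and introduce canonical coordinates $(x,y)$ by
\begin{equation}\label{eq:xy}
\lambda=\lambda_0+aQ,\quad \mu=P/a,\qquad Q=(x-y)/\sqrt2,\quad P=(x+y)/\sqrt2 .
\end{equation}
Then $(P_J)$ becomes $\hbar\,dx/dz=\cH_y$, $\hbar\,dy/dz=-\cH_x$, where
\begin{equation}\label{eq:H}
\cH=xy+h=\frac{g(\lambda_0+aQ)}{2g(\lambda_0)}P^2-\frac{V(\lambda_0+aQ)-V(\lambda_0)}{\omega}-\hbar\frac{\partial_z\lambda_0}{a}P-\hbar\frac{\partial_za}{a}QP .
\end{equation}
The next lemma is proved in Appendix \ref{app:asym}. Its constants are locally uniform in $\bc$.

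\begin{lemm}\label{lem:bound}
Let $r=\max(|x|,|y|)$ and $|\hbar|\le1$.

\noindent(i) Outside a fixed neighborhood of the turning points and simple-poles, $h$ is holomorphic for $r<r_0$ and $|h|\le C(r^3+|\hbar|r)$. At each end, $h$ has a convergent Puiseux expansion in $t$.

\noindent(ii) Let $\tau$ be a simple turning point (resp., a simple-pole), and let $z(\tau)=0$. Near $\tau$ we have $|h|\le C|z|^{-1/2}(r^3+|\hbar|r)$ for $r<r_0|z|^{1/2}$. The sign of $a$ can be chosen so that $(\lambda_0-\lambda_0(\tau))/a\sim i\sqrt{5z/24}$ (resp., $\sqrt{z/8}$). Then, as $\eta\to\infty$, the function $\eta\cH(\hbar Z,\hbar^{1/2}x,\hbar^{1/2}y)$ converges locally uniformly to the Hamiltonian \eqref{eq:H} of $(P_{\rm I})$ (resp., $(P_{\rm III'})_{D_8}$) with $\eta=1$.
\end{lemm}

We call this limit the {\it model} at $\tau$, and we always choose this sign of $a$.

Following \cite{T1}, we construct formal solutions from the Birkhoff normal form
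\begin{equation}\label{eq:nf}
\hbar\frac{dX}{dz}=\Omega(z,I)X,\qquad \hbar\frac{dY}{dz}=-\Omega(z,I)Y,\qquad I=XY .
\end{equation}
Let $\D=X\partial_X-Y\partial_Y$ and $\cL=\hbar\partial_z+\Omega\D$. The monomial $X^jY^k$ has {\it weight} $j-k$, and $[f]_m$ denotes the part of $f$ of weight $m$. We seek $\Omega$ and a map $\Psi:(X,Y)\mapsto(x,y)=(X+u,Y+v)$ with
\begin{equation}\label{eq:conj}
\cL x=\cH_y,\qquad \cL y=-\cH_x,\qquad [x]_1=X,\qquad [y\,\D x]_0=I .
\end{equation}

\begin{lemm}\label{lem:equiv}
For formal or convergent series, \eqref{eq:conj} is equivalent to $\Omega=1+[h_y]_1/X$ together with
\begin{equation}\label{eq:fix}
\begin{aligned}
(\hbar\partial_z+\D-1)u&=[h_y-(\Omega-1)\D u]_{\ne1},& [u]_1&=0,\\
(\hbar\partial_z+\D+1)[v]_{\ne-1}&=[-h_x-(\Omega-1)\D v]_{\ne-1},\quad& [v]_{-1}&=-[v\,\D u]_0/X .
\end{aligned}
\end{equation}
Here $h_x,h_y$ are evaluated at $\Psi$. The Jacobian ${\cal J}$ of $\Psi$ satisfies $\cL{\cal J}=0$ and $[{\cal J}]_0=1$.
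\end{lemm}

\begin{proof}
These are the components of \eqref{eq:conj}, except for the part of weight $-1$ of its second equation. Suppose that $\cL y=-\cH_x+Y\varrho(z,I)$. Since $\cL$ commutes with $\D$,
\[
0=\hbar\partial_z[y\,\D x]_0=[\cL y\,\D x-\D y\,\cL x]_0=-[\D(\cH\circ\Psi)]_0+\varrho\,Y[\D x]_1=\varrho I .
\]
Hence $\varrho=0$. Both flows preserve area, so $\cL{\cal J}=0$. In the coordinates $(\log X,I)$ we have ${\cal J}=\partial_I(y\,\D x)-\D(y\,\partial_Ix)$, so $[{\cal J}]_0=1$.
\end{proof}

Give $X,Y$ degree $1$ and $\hbar$ degree $2$. Then \eqref{eq:fix} is a recursion on the degree, and it has a unique formal solution with $u,v$ of degree at least $2$. We denote it by $\hat\Psi,\hat\Omega$. On formal series of weight $m\ne0$ the operator $\cL$ is injective, so $\hat\Psi$ is canonical. Let $\hat\Phi$ be a primitive of $\eta\,\hat\Omega(z,\hbar\nu)\,dz$. Substitution of
\begin{equation}\label{eq:XY}
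X=\eta^{-1/2}\alpha\,e^{\hat\Phi},\qquad Y=\eta^{-1/2}\beta\,e^{-\hat\Phi}
\end{equation}
into $\hat\Psi$ and \eqref{eq:xy} gives the 2-parameter solution \eqref{eq:2par}.

The first terms of $\hat\Omega$ are
\begin{equation}\label{eq:Om}
\hat\Omega=1+\varpi(z)I+O\bigl((|I|+|\hbar|)^2\bigr).
\end{equation}
There is no term linear in $\hbar$. Indeed, to this order the equilibrium of \eqref{eq:H} moves in the $P$-direction, and the quadratic part changes by a multiple of $QP=(x^2-y^2)/2$, which has no part of weight $0$. We have $z\varpi\to-1$ at a simple turning point or a simple-pole (Appendix \ref{app:asym}).

\begin{lemm}\label{lem:gauge}
Let $(X,Y)\mapsto(X',Y')$ be a formal canonical map, depending on $t$ and $\hbar$, which fixes the origin at $\hbar=0$. Suppose that it conjugates two normal forms whose functions $\omega$ agree at $\hbar=0$. Then it is a {\rm gauge transformation} $(X',Y')=(Xe^{b},Ye^{-b})$ with $b=b(t,I,\hbar)$.
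\end{lemm}

\begin{proof}
We have $\cL(X'Y')=0$, so $X'Y'$ has weight $0$. Hence $\cL X'=(1+\cdots)X'$ with a factor of weight $0$, and this forces $X'$ to have weight $1$. In the same way $Y'$ has weight $-1$. The Jacobian is then $\partial_I(X'Y')$, so $X'Y'=I$.
\end{proof}

\subsection{Normalization at a turning point}

For $\nu\neq0$ the form $\hat\Omega\,dz$ is not odd in $\omega$, so the usual contour integral does not determine a primitive. We use B\"acklund transformations instead.

By Appendix \ref{app:back}, there are a basis $\{e\}$ of the parameter space and commuting canonical B\"acklund transformations $T_e$ which shift $\bc$ to $\bc+\hbar e$. They are holomorphic near $(\lambda_0,0)$ and fix this point when $\hbar=0$. By Lemma \ref{lem:gauge}, $T_e$ acts as $X\mapsto Xe^{\hat b_e}$. Put $I=\hbar\nu$, let $\partial_e$ be the derivative along $e$, and define
\[
\delta_ef=f(\bc+\hbar e)-f(\bc),\qquad \M_e=\sum_{n\ge0}\frac{B_n}{n!}\hbar^{n-1}\partial_e^n .
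\]
Here $B_n$ is the Bernoulli number, so that $\M_e\delta_e=\partial_e$. Since the $T_e$ conjugate the flows and commute, we have $\partial_t\hat b_e=\delta_e(\eta\omega\hat\Omega)$ and $\delta_e\hat b_{e'}=\delta_{e'}\hat b_e$. Thus, in the coordinates $\bc=\sum c_ee$, the form
\[
\hat\Theta=\eta\omega\hat\Omega\,dt+\sum_e(\M_e\hat b_e)\,dc_e=\sum_{n\ge-1}\eta^{-n}\Theta_n
\]
is closed. The form $\Theta_n$ is homogeneous of degree $-n$ for the Euler vector field $E$ of Appendix \ref{app:back}. For $n\ge1$ it therefore has the primitive
\begin{equation}\label{eq:Phin}
\Phi_n=-\Theta_n(E)/n .
\end{equation}

\begin{defi}\label{def:norm}
Let $\tau$ be a simple turning point or a simple-pole, and let $z(\tau)=0$. Let $\kappa$ be the primitive of $\varpi\,dz$ with $\kappa+\log z\to0$ at $\tau$. The solution $\lambda_\tau(t,\eta;\alpha,\beta)$ {\it normalized at $\tau$} is \eqref{eq:2par} with
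\[
\hat\Phi_\tau=\eta z+\nu\bigl(\kappa-\log(60\eta)\bigr)+\sum_{n\ge1}\eta^{-n}\Phi_n .
\]
\end{defi}

\begin{rem}\label{rem:cov}
The $\Phi_n$ depend neither on $\tau$ nor on a path. A change of $\tau$ or of the path therefore multiplies $\alpha$, and divides $\beta$, by $e^{C\eta+C'\nu}$, where $C$ and $C'$ come from the changes of $z$ and $\kappa$. A homogeneous gauge transformation with $b=O(|I|+|\hbar|)$ adds $db$ to $\hat\Theta$ and $b$ to $\hat\Phi_\tau$, so it does not affect $\lambda_\tau$. For the same reason, reversing $\omega$ exchanges $\alpha$ and $\beta$ up to elementary factors and replaces $\nu$ by $-\nu$.
\end{rem}

\section{Borel sums and Voros coefficients of 2-parameter solutions}\label{sec:main}

\subsection{Borel summability and the connection formula on Stokes curves}

We call $\sum f_n\eta^{-n}$ {\it Borel summable} if there is a holomorphic function $f$ on a sector $|\arg\eta|<\pi/2+\epsilon$, $|\eta|>\eta_0$, such that
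\[
\Bigl|f-\sum_{n<N}f_n\eta^{-n}\Bigr|\le C^{N+1}N!\,|\eta|^{-N}\qquad(N\ge0),
\]
locally uniformly in the other variables. By Watson's theorem $f$ is unique and equals the Borel sum, which we denote by $\cS$. Terms proportional to $\eta$ or $\log\eta$ are left unchanged. Summation commutes with differentiation, integration, composition and inversion (see \cite{Ba}).

\begin{theo}\label{thm:sum}
Let $t_0$ lie in a Stokes region of $(P_J)$. There is $\rho>0$ such that $\hat\Psi$ and $\hat\Omega$ are Borel summable, uniformly for $|X|,|Y|<\rho$ and for $(t,\bc)$ near the given point. The sums satisfy \eqref{eq:conj}, and $\cS[\hat\Psi]$ is canonical.

Consequently, if $X,Y$ are given by \eqref{eq:XY} with a primitive of $\eta\cS[\hat\Omega]dz$, then $\sum\cS[\lambda^{(j,k)}]X^jY^k$ converges for $|X|,|Y|<\rho$ and solves $(P_J)$. The values $(\lambda,\mu)$ of these solutions at $t_0$ cover a neighborhood of $(\lambda_0(t_0),0)$ which is independent of $\eta$.
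\end{theo}

Next let $\Gamma$ be a Stokes curve from a simple turning point or a simple-pole $\tau$. Choose $\omega$ so that $z>0$ on $\Gamma$. We assume that $\Gamma$ and its neighbors $\arg z=\pm\pi$ tend to ends. Let $U_\pm$ be the Stokes region on the side $\pm\im z>0$ of $\Gamma$, and let $\cS_\pm$ denote summation there.

\begin{theo}\label{thm:conn}
(i) The series $\hat\Phi_\tau$ is Borel summable in $U_\pm$, uniformly for bounded $\nu$.

\noindent(ii) Let $t_1\in\Gamma$ and let $\eta>0$ be large. The sums of $\hat\Psi$ and $\hat\Phi_\tau$ extend from both sides to a neighborhood of $t_1$. If $\nu$ is bounded and $|X|,|Y|<\rho$ at $t_1$, with $\rho$ small, then
\[
\cS_+[\lambda_\tau(t,\eta;\alpha,\beta)]=\cS_-[\lambda_\tau(t,\eta;\tilde\alpha,\tilde\beta)],
\]
where $(\alpha,\beta)\mapsto(\tilde\alpha,\tilde\beta)$ is the corresponding map of the model. In particular this map is independent of $J$, $\bc$ and $\eta$. If $\tau$ is a turning point, it is given by \eqref{eq:conn}, with $\tilde\nu\to\nu$ as $\alpha\to0$.
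\end{theo}

\subsection{Voros coefficients of $(P_{\rm III'})_{D_6}$}

Put $c_p=(c_\infty+c_0)/2$ and $c_m=(c_\infty-c_0)/2$. The equation $(P_{\rm III'})_{D_6}$ has four ends, and we fix the sign of $\omega$ at each of them (cf.\ Remark \ref{rem:cov}):
\[
\begin{array}{llll}
\infty_p:&\lambda_0^2\sim t,\quad t\omega\sim2\lambda_0;\qquad&0_{c_\infty}:&\lambda_0\sim c_\infty,\quad t\omega\sim c_\infty;\\
\infty_m:&\lambda_0^2\sim-t,\quad t\omega\sim2\lambda_0;\qquad&0_{c_0}:&\lambda_0\sim t/c_0,\quad t\omega\sim c_0 .
\end{array}
\]

\begin{defi}
Define the formal series $G(t,I,\hbar)$ by $[\log\lambda]_1=aXe^{G}/(\sqrt2\lambda_0)$. The {\it Voros coefficient} for an end $*$ is the termwise limit
\[
W_*=\lim_{t\to*}W(t),\qquad W(t)=G(t,\hbar\nu,\hbar)+\sum_{n\ge1}\eta^{-n}\Phi_n(t,\nu).
\]
\end{defi}

Thus $e^{W_*}$ is the ratio, at $*$, of the first harmonic of $\log\lambda_\tau$ to its leading term. Let $B_n(s)$ be the Bernoulli polynomials, and put
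\[
\cB(c,s)=\sum_{n\ge1}\frac{(-1)^{n+1}B_{n+1}(s)}{n(n+1)}(c\eta)^{-n},\qquad
{\cal K}(c,\nu)=\cB(c,\nu)-2\cB(c,2\nu)-2\cB(c,1+2\nu).
\]

\begin{theo}\label{thm:voros}
The limits $W_*$ exist and are given by
\begin{align*}
W_{\infty_p}&=\cB(c_p,\tfrac12+\nu),&
W_{0_{c_\infty}}&=\cB(c_p,\tfrac12+\nu)+\cB(c_m,\tfrac12+\nu)+{\cal K}(c_\infty,\nu),\\
W_{\infty_m}&=\cB(c_m,\tfrac12+\nu),&
W_{0_{c_0}}&=\cB(c_p,\tfrac12+\nu)-\cB(c_m,\tfrac12-\nu)+{\cal K}(c_0,\nu).
\end{align*}
\end{theo}

\begin{rem}
In the notation of \cite{Iw}, $\cB(c,\frac12)={\cal F}(c,\eta)$ and $\cB(c,0)=\cB(c,1)={\cal G}(c,\eta)$. At $\nu=0$ we recover the formulas of \cite{Iw}, and the coefficient $-3$ found there splits as $1-4$. Similar products of gamma functions occur in the isomonodromic connection formulas at fixed singular points (\cite{Ji}).
\end{rem}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{An exact Birkhoff normal form}

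We call a domain $D$ in the $z$-plane a {\it $K$-strip} for $\eta$ if $\eta D$ is the region between the graphs of two $K$-Lipschitz functions on ${\mathbb R}$. One of the two functions may be infinite. Every point of $\eta D$ then lies on a $K$-Lipschitz graph contained in $\eta D$.

Let $m\ne0$ be an integer and let $f$ be bounded and holomorphic on $D$. The equation $(\hbar\partial_z+m)u=f$ has exactly one bounded solution, and
\begin{equation}\label{eq:green}
u(z)=\eta\int^ze^{m\eta(s-z)}f(s)\,ds,\qquad \sup|u|\le\frac{1+K}{|m|}\sup|f| .
\end{equation}
The integral runs along such a graph from $\re(m\eta s)=-\infty$. By Cauchy's theorem it does not depend on the graph.

For $w=(u,v)=\sum(u_{jk}(z),v_{jk}(z))X^jY^k$ and a radius $r>0$, put
\[
\|w\|=\sum_{j,k}(1+|j-k|)\,r^{j+k-1}\bigl(\sup_D|u_{jk}|+\sup_D|v_{jk}|\bigr).
\]
The following is a non-autonomous analogue of Moser's convergence theorem \cite{Mo}.

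\begin{prop}\label{prop:nf}
There are $\varepsilon_0,C>0$, depending only on $K$, with the following property. Let $D$ be a $K$-strip. Let $h$ be holomorphic on $D\times\{|x|,|y|<4r\}$, with $|h|\le\varepsilon r^2$ and $\varepsilon\le\varepsilon_0$. Then \eqref{eq:conj} has exactly one solution with $\|w\|\le1/10$. It satisfies $\|w\|+\sup|\Omega-1|\le C\varepsilon$, it is canonical, and it is holomorphic in $\eta$ and in any parameters of $h$.

The solution does not change if $D$ is replaced by a smaller strip, or if $r$ is decreased through values for which the hypothesis holds.
\end{prop}

\begin{proof}
By scaling we may take $r=1$. The norm $|f|=\sum\sup|f_{jk}|$ is submultiplicative, and division by $X$ is an isometry on multiples of $X$. By Cauchy's inequality, on the ball $\|w\|\le1/10$ the series $h_x\circ\Psi$, $h_y\circ\Psi$ and $\Omega-1$ have norm and Lipschitz constant $O(\varepsilon)$. The same holds for $(\Omega-1)\D w$, because $|\D w|\le\|w\|$.

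By \eqref{eq:green}, the inverses of the operators on the left of \eqref{eq:fix} are bounded by $3(1+K)$ from $|\cdot|$ to $\|\cdot\|$. Thus they recover the derivative lost in $\D w$. The remaining term $[v\,\D u]_0/X$ vanishes at $w=0$ and has Lipschitz constant at most $1/5$. For small $\varepsilon_0$, \eqref{eq:fix} is therefore a fixed point equation for a map of the ball with Lipschitz constant at most $1/4$ and value $O(\varepsilon)$ at $0$. This gives existence, uniqueness, the bound and the holomorphy.

On smaller bidiscs $[{\cal J}]_m$ is bounded and satisfies $(\hbar\partial_z+m\Omega)[{\cal J}]_m=0$. Along a Lipschitz graph $\re(\eta\Omega\,dz)\ge|\eta\,dz|/(2+2K)$. Hence $[{\cal J}]_m=0$ for $m\ne0$, and ${\cal J}=1$. The last assertion follows from uniqueness, since we may assume $C\varepsilon_0\le1/20$, and halving $r$ at most doubles $\|w\|$.
\end{proof}

For small $\varepsilon_0$, the map $\Psi$ is injective on the bidisc of radius $3r/4$, and its image contains the bidisc of radius $2r/3$.

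In the next lemma the $\hbar$ inside $h$ is treated as an independent holomorphic parameter $\hbar'$. The iteration in the proof is the one used for 0-parameter solutions in \cite{Ni}.

\begin{lemm}\label{lem:gev}
Suppose that $D$ contains the disc $|z-z_0|<d$. There are $w_n$ and $\Omega_n$, independent of $\hbar$ and determined by the germ of $h$ at $z_0$, such that at $z_0$
\[
\Bigl\|w-\sum_{n<N}w_n\hbar^n\Bigr\|+\sup\Bigl|\Omega-\sum_{n<N}\Omega_n\hbar^n\Bigr|\le(MN|\hbar|/d)^N\qquad(N\ge1).
\]
Here $M$ is an absolute constant.
\end{lemm}

\begin{proof}
We use the norm $\|\cdot\|$ at each fixed $z$. Dividing \eqref{eq:fix} by $\D\mp1$, we write it as
\[
w={\cal G}(z,w)-\hbar\,{\sf P}\partial_zw .
\]
Here ${\sf P}$ is linear of norm at most $1$. The map ${\cal G}$ is holomorphic, has Lipschitz constant at most $1/4$, and sends the ball of radius $1/10$ into the ball of radius $1/20$. This equation has a unique formal solution $\sum w_n\hbar^n$ with $w_0$ in the ball.

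Let $|\hbar|\le\hbar_N=d/(2N)$ and $w^{[0]}=0$. On the disc of radius $d(1-j/N)$ define $w^{[j]}$ by $w^{[j]}={\cal G}(z,w^{[j]})-\hbar{\sf P}\partial_zw^{[j-1]}$. Cauchy's inequality shows that $w^{[j]}$ stays in the ball and that
\[
\sup\|w-w^{[j]}\|\le\frac{4N|\hbar|}{3d}\sup\|w-w^{[j-1]}\| .
\]
At $z_0$, the function $w^{[N]}$ is bounded and holomorphic for $|\hbar|\le\hbar_N$, and it agrees with the formal solution modulo $\hbar^N$. Cauchy's inequality in $\hbar$ proves the estimate for $|\hbar|\le\hbar_N/2$. It also gives $\|w_n\|\le\hbar_N^{-n}$ for $n<N$, which implies the estimate for $|\hbar|>\hbar_N/2$. The same argument applies to $\Omega$, a bounded Lipschitz holomorphic function of $w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sum}}\label{sec:pfsum}

Let $z(t_0)=0$. Near an end there is a local coordinate $\zeta$ in which $z=C\log\zeta$ or $z=\zeta^{-k}+C\log\zeta$ up to a constant, with $2k\in{\mathbb Z}_{>0}$ (\cite[\S6]{St}). So if a horizontal ray tends to an end, so does a whole sector around it. Hence, for small $d,\epsilon>0$, the inverse function $t(z)$ extends to
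\begin{equation}\label{eq:bow}
\{|\im z|<d+\epsilon|\re z|\}
\end{equation}
and stays away from the turning points and simple-poles. This holds uniformly for nearby $\bc$.

For an interval $\Sigma\subset[-\epsilon/2,\epsilon/2]$, let $D_\Sigma$ be the union of the strips $|\im(e^{-i\vartheta}z)|<d/2$ with $\vartheta\in\Sigma$. If $\Sigma=\mp[\epsilon/4,\epsilon/2]$, this is a $K$-strip for
\[
-\pi/4\le\pm\arg\eta\le\pi/2+\epsilon/8,
\]
with $K=K(\epsilon)$. By Lemma \ref{lem:bound}(i), Proposition \ref{prop:nf} applies with $\varepsilon=O(r+|\hbar'|/r)$. We fix a small $r$ and then take $\hbar'$ small. For $|\arg\eta|\le\pi/4$, both solutions are restrictions of the solution on $D_{[-\epsilon/2,\epsilon/2]}$. Near $t_0$ they therefore define one holomorphic function on $|\arg\eta|<\pi/2+\epsilon/8$.

Lemma \ref{lem:gev} shows that this function is the Borel sum of its expansion, and this remains so after we put $\hbar'=\hbar$. The expansion solves \eqref{eq:fix}. For $\hbar'=0$ we have $\|w\|=O(r)$ for all small $r$, so the expansion starts in degree $2$. Hence it equals $\hat\Psi-{\rm id}$. The other assertions follow from Proposition \ref{prop:nf}. $\Box$

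\subsection{Proof of Theorem \ref{thm:conn}}

We need a lemma on difference equations.

\begin{lemm}\label{lem:EM}
Let $f(\bc,\eta)=O(|\eta|)$ be holomorphic on the product of a ball and a sector $|\arg\eta|<\pi/2+\epsilon$, $|\eta|>\eta_0$. If $\delta_ef=\cS[\hat b]$, then $\partial_ef=\cS[\M_e\hat b]$ on a smaller ball.
\end{lemm}

\begin{proof}
The Euler--Maclaurin formula for $s\mapsto\partial_ef(\bc+s\hbar e)$ on $[0,1]$ gives
\[
\Bigl|\partial_ef-\sum_{n\le N}\frac{B_n}{n!}\hbar^{n-1}\partial_e^n\delta_ef\Bigr|\le|\hbar|^N\sup|\partial_e^{N+1}f| .
\]
In the $n$-th term, expand $\delta_ef$ to order $N-n$. The claim follows from Cauchy's inequality, $|B_n|\le n!$ and $n!(N-n)!\le N!$.
\end{proof}

\noindent{\it Step 1. Two normalizing maps.}
As in Section \ref{sec:pfsum}, the hypothesis on $\Gamma$ implies that $t(z)$ extends to the domain \eqref{eq:bow} cut along $(-\infty,0]$. There it approaches a turning point or a simple-pole only as $z\to0$. This holds for $\bc$ in a fixed ball, and we may decrease $\epsilon$ without changing the ball or $d$. Let $|\arg\eta|\le\pi/2-2\epsilon$, and put
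\[
D_\pm=\bigl\{\epsilon\min(L|\hbar|,\,2L|\hbar|-\re z)<\pm\im z<d+\epsilon|\re z|\bigr\}.
\]
These are $K$-strips with $K=K(\epsilon)$. Both contain the part $z>2L|\hbar|$ of $\Gamma$.

Fix a large $R$. By Lemma \ref{lem:bound}, Proposition \ref{prop:nf} applies on $D_\pm$ with $r=R|\hbar|^{1/2}$ and $\varepsilon=O(L^{-1/2})$. For large $L$ we obtain solutions $\Psi_\pm,\Omega_\pm$. Comparing them on thin horizontal strips, we see that they continue the Borel sums from $U_\pm$.

Put $Z=\eta z$. At a point with $|Z|$ large, $|z|$ small and $0\le\pm\arg z\le\pi/2$, we may replace $L$ by $|Z|/4$. Then $D_\pm$ contains a disc of radius $\asymp|z|$ about the point, and $r$ may be increased to a value $\asymp|z|^{1/2}$. Proposition \ref{prop:nf}, Lemma \ref{lem:gev} with $N=2$, and \eqref{eq:Om} give, at the original radius,
\begin{equation}\label{eq:match}
\|w_\pm\|=O(|Z|^{-1/2}),\qquad \Omega_\pm=1+\hbar\nu\varpi(z)+O(|Z|^{-2})
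\end{equation}
at that point. Similarly, at a fixed distance from $\tau$ the maps $\Psi_\pm$ extend to a bidisc of fixed radius.

\medskip\noindent{\it Step 2. The form of the connection map.}
On $\Gamma$ write $\Psi_-^{-1}\circ\Psi_+=(\tilde X,\tilde Y)$ and $\tilde I=\tilde X\tilde Y$. This map is close to the identity. Along $\Gamma$, a solution with $X=0$ stays in the bidisc as $z\to+\infty$. Its coordinate $\tilde X$ is then bounded, and hence zero. Therefore $\tilde X=Xe^\chi$ with $\chi$ small, and
\[
\cL_+\tilde I=0,\qquad \cL_+\chi=\Omega_-(z,\tilde I)-\Omega_+(z,I).
\]
A nonzero solution of $\cL_+f=0$ of negative weight is unbounded as $z\to+\infty$. So $\tilde I$ has no part of negative weight, and then neither has $\chi$. Both are thus holomorphic in $(X,I)$. The residue at $X=0$ of
\begin{equation}\label{eq:sympl}
d\tilde I\wedge(d\log X+d\chi)=dI\wedge d\log X
\end{equation}
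gives $[\tilde I]_0=I$.

Given a primitive $\Phi_+$ of $\eta\Omega_+dz$, put $\Phi_-=\Phi_++[\chi]_0$. This is a primitive of $\eta\Omega_-dz$. In terms of the constants in \eqref{eq:XY}, the connection map is
\begin{equation}\label{eq:shape}
\tilde\nu=\nu+\sum_{m\ge1}\sigma_m(\nu)\alpha^m,\qquad \log(\tilde\alpha/\alpha)=\sum_{m\ge1}\chi_m(\nu)\alpha^m .
\end{equation}
By \eqref{eq:sympl}, the $\sigma_m$ determine the $\chi_m$ recursively. Adding $C(\nu)$ to $\Phi_+$ multiplies $\sigma_m$ by $e^{mC(\nu)}$.

\medskip\noindent{\it Step 3. The limit $\eta\to\infty$.}
Put $\Phi^{\rm lead}=\eta z+\nu(\kappa-\log(60\eta))$. Provisionally we require $\Phi_+=\Phi^{\rm lead}$ at a fixed small $z>0$. By \eqref{eq:match},
\begin{equation}\label{eq:lead}
\Phi_\pm=\Phi^{\rm lead}+O(|Z|^{-1/2}).
\end{equation}
Consider a sequence of $(\bc,\eta)$ with $\eta\to\infty$ along which $\bc$ and $\arg\eta$ converge. The domains $\eta D_\pm$ converge to $K$-strips with one infinite side. By Lemma \ref{lem:bound}(ii), Montel's theorem and the uniqueness in Proposition \ref{prop:nf}, the rescaled maps $\Psi_\pm$ converge to those of the model. The maps of the model for different limits of $\arg\eta$ continue each other, because the intersection of their domains is again a strip.

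By \eqref{eq:lead}, $\Phi_\pm$ converges to the primitive $Z-\nu\log(60Z)+o(1)$ of the model. We can evaluate \eqref{eq:shape} at $|Z|=3L$. It follows that
\begin{equation}\label{eq:limit}
\sigma_m\to\sigma_m^{\rm mod}\qquad(\eta\to\infty),
\end{equation}
uniformly in $\bc$, in $\arg\eta$ and in $|\nu|\le R$. The map of $(P_{\rm I})$ is \eqref{eq:conn}, and that of $(P_{\rm III'})_{D_8}$ is not the identity (Appendix \ref{app:PI}). We can therefore fix $k$ with $\sigma_k^{\rm mod}\not\equiv0$.

\medskip\noindent{\it Step 4. Periodicity.}
We use the following principle.

\smallskip
$(*)$ {\it A bounded holomorphic function of $(\bc,\eta)$ which is invariant under the scaling of Appendix \ref{app:back}, and is annihilated by every $\delta_e$, is constant.}
\smallskip

\noindent Indeed, if $\epsilon$ is small compared with the ball, complex scaling extends the function to $|\arg\eta|<\pi/2+\epsilon$ over a smaller ball. By Lemma \ref{lem:EM} it is independent of $\bc$, and by scaling it is independent of $\eta$.

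Summing the formal identity which defines $\hat b_e$, we see that
\[
\Psi_\pm(\bc+\hbar e)^{-1}\circ T_e\circ\Psi_\pm(\bc)
\]
is, in $U_\pm$, the gauge transformation with $b_e^\pm=\cS_\pm[\hat b_e]$. By analytic continuation in $t$, it is a gauge transformation on $\Gamma$ as well. Thus $T_e$ preserves both $\nu$ and $\tilde\nu$. It multiplies $\alpha$ by $e^{\gamma^+}$ and $\tilde\alpha$ by $e^{\gamma^-}$, where $\gamma^\pm=b_e^\pm-\delta_e\Phi_\pm$. From \eqref{eq:shape} we get
\begin{equation}\label{eq:per}
\sigma_m(\bc+\hbar e)\,e^{m\gamma^+}=\sigma_m(\bc),\qquad e^{\gamma^-}=e^{\gamma^+}.
\end{equation}

We may assume that $\sigma_k^{\rm mod}$ has no zero on $|\nu|=R$. The zeros of $\sigma_k$ in $|\nu|<R$ do not depend on the choice of $\Phi_+$. By \eqref{eq:per}, their power sums satisfy the hypotheses of $(*)$. So these zeros are exactly those of $\sigma_k^{\rm mod}$. By \eqref{eq:limit}, we can now add a function $C(\nu,\bc,\eta)=o(1)$ to $\Phi_\pm$ so that $\sigma_k=\sigma_k^{\rm mod}$.

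The new $\Phi_\pm$ are characterized by this equality and by $\Phi_\pm-\Phi^{\rm lead}=o(1)$ at fixed $t$. Hence they are invariant under scaling. Now \eqref{eq:per} gives $e^{k\gamma^\pm}=1$, so $\gamma^\pm$ is constant and $(*)$ applies to every $\sigma_m^k$. Together with \eqref{eq:limit}, this gives $\sigma_m=\sigma_m^{\rm mod}$ for all $m$. The connection map is therefore that of the model.

\medskip\noindent{\it Step 5. Summability of the phase.}
It remains to prove that $\Phi_\pm=\cS_\pm[\hat\Phi_\tau]$. Take a point of $U_\pm$ near $\tau$, and extend $f=\Phi_\pm-\Phi^{\rm lead}$ by scaling to $|\arg\eta|<\pi/2+\epsilon$. We have $\delta_e\Phi_\pm=\cS_\pm[\hat b_e]+{\rm const}$ and $f=o(1)$. By Lemma \ref{lem:EM} and Theorem \ref{thm:sum}, the differential of $f$ in $(t,\bc)$ is the Borel sum of $\sum_{n\ge1}\eta^{-n}\Theta_n$. Scaling invariance gives $\eta\partial_\eta f=df(E)$. Hence
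\[
f=-\int_\eta^\infty df(E)\,\frac{d\eta}{\eta}=\cS_\pm\Bigl[\sum_{n\ge1}\eta^{-n}\Phi_n\Bigr]
\]
by \eqref{eq:Phin}. Integration in $t$ extends this to all of $U_\pm$. Finally, $R$ was arbitrary, and the identity theorem extends the connection formula to the bidisc of fixed radius at $t_1$. $\Box$

\subsection{Proof of Theorem \ref{thm:voros}}

As in \cite{Iw}, we derive difference equations. In this subsection $\mu$ denotes the momentum of the polynomial Hamiltonian
\[
tH=\lambda^2\mu^2-(\lambda^2+(c_0-\hbar)\lambda-t)\mu+(c_p-\hbar/2)\lambda .
\]
The transformations $T_1$ and $T_2$ of \cite[\S4]{Iw} add $\hbar$ to $c_p$ and to $c_m$ respectively. We mark transformed quantities by a prime and put $k=c_m+\hbar/2$. We need only the identities
\begin{equation}\label{eq:T}
T_1:\ \ t\mu'=\lambda^2(\mu-1)+k\lambda+t,\qquad\quad
T_2:\ \ \lambda'=\frac{t(\mu-1)}{\lambda(\mu-1)+k}.
\end{equation}

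Let $R_j=[\log\lambda']_1/[\log\lambda]_1$ for $T_j$. This ratio does not depend on the gauge, and
\[
\log R_j=\hat b_j+\delta_j\bigl(G+\log(a/\lambda_0)\bigr).
\]
Hence $\partial_jW(t)$ is the part of $\M_j\log R_j$ with negative powers of $\eta$.

We compute $R_j$ in the limit $t\to*$. Suppose that in some canonical coordinates the Hamiltonian has a Puiseux expansion with an autonomous limit. The recursion \eqref{eq:fix} then shows that the formal normalizing map converges termwise to one of the limit system. By Lemma \ref{lem:gauge} we may use this map in place of $\hat\Psi$. All limits below are termwise and locally uniform in $\bc$.

\medskip\noindent{\it The end $0_{c_0}$.} Put $\lambda=tq$ and $\mu=p/t$. For the time $\log t$, the Hamiltonian tends to $q^2p^2-c_0qp+p$. The canonical map
\[
q=\frac{(c_0+I-Y)(1+X)}{(c_0+2I)^2},\qquad p=\frac{(c_0+2I)^2X}{(1+X)^2}
\]
reduces it to $c_0I+I^2$, and $[\log q]_1=X$. The identities \eqref{eq:T} become
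\[
p'/t=q^2p+kq+1+O(t),\qquad tq'=p/(qp+k)+O(t).
\]
We have
\[
[p]_1=(c_0+2I)^2X,\qquad [q]_1=\frac{(c_0+I)X}{(c_0+2I)^2},\qquad [q^2p]_1=(c_0+I)[q]_1 .
\]
Moreover, $p$ and $qp+I$ contain only positive weights. Comparing the parts of weight $1$, we obtain
\[
R_1\sim t\,\frac{(c_0+I)(c_p+I+\hbar/2)}{(c_0+2I)^2(c_0+\hbar+2I)^2},\qquad
R_2\sim\frac1t\,\frac{(c_0+2I)^2(c_0-\hbar+2I)^2}{(c_0-\hbar+I)(c_m-I+\hbar/2)} .
\]
Up to factors independent of $\bc$, these are the ratios $\Pi'/\Pi$ for
\[
\Pi=\frac{\Gamma(c_p\eta+\frac12+\nu)\,\Gamma(c_0\eta+\nu)}{\Gamma(c_m\eta+\frac12-\nu)\,\Gamma(c_0\eta+2\nu)^2\,\Gamma(c_0\eta+1+2\nu)^2}.
\]

\noindent{\it The end $\infty_p$.} Put $\lambda=t^{1/2}q$ and $\mu=t^{-1/2}p$. For the time $z$, the Hamiltonian tends to $\frac12\{(1-q^2)p+(c_p-\hbar/2)(q-1)\}$ up to a constant. The canonical map
\[
q=\frac{1-Y}{1+Y},\qquad p=\tfrac12(1+Y)\bigl(c_p-\hbar/2+X(1+Y)\bigr)
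\]
reduces it to $I$, and $[\log q]_{-1}=-2Y$. The identities \eqref{eq:T} become $t^{-1/2}p'\sim1-q^2$ and $q'\sim1/q$. Their parts of weight $-1$ give $(c_p+\hbar/2+I)Y'\sim8t^{1/2}Y$ and $Y'\sim-Y$ respectively.

At this end $h\to0$ (Appendix \ref{app:asym}), so $\hat\Psi$ tends to the identity. Hence $[\log\lambda]_1[\log\lambda]_{-1}\sim-I/(2t^{1/2})$, which is independent of $\bc$. Therefore
\[
R_1\sim(c_p+I+\hbar/2)/(8t^{1/2}),\qquad R_2\sim-1 ,
\]
and this time $\Pi=\Gamma(c_p\eta+\frac12+\nu)$.

\medskip
The negative powers of $\eta$ in the Stirling series of $\log\Gamma(c\eta+s)$ form the series $\cB(c,s)$. Since $\M_j\delta_j=\partial_j$, in both cases $\partial_jW(t)$ tends to $\partial_j$ of the asserted expression.

Next, $t\partial_tW\to0$. Indeed, each coefficient of $G$ is a Puiseux series with a finite limit. At $0_{c_0}$ we have $t\omega\hat\Omega\to c_0+2I$. At $\infty_p$ the coefficient of $I^j\hbar^l$ in $\hat\Omega$ is $O(|z|^{-j-l})$, as one sees by rescaling $(x,y)$ by $z^{1/2}$. Euler's relation $-nW_n=E\,W_n$, for the coefficient $W_n$ of $\eta^{-n}$, now gives the formulas for $W_{0_{c_0}}$ and $W_{\infty_p}$.

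The other two formulas follow from the symmetries $(\lambda,c_\infty,c_0)\mapsto(t/\lambda,c_0,c_\infty)$ and $(t,c_0)\mapsto(-t,-c_0)$. These are canonical, they normalize the group generated by $T_1$ and $T_2$, and they preserve $[\log\lambda]_1$ up to sign. Here we use Remark \ref{rem:cov} and
\begin{equation}\label{eq:refl}
\cB(-c,s)=-\cB(c,1-s).\qquad\Box
\end{equation}

\section{Connection formulas for parametric Stokes phenomena}\label{sec:para}

In this section we consider $(P_{\rm III'})_{D_6}$, with $\eta>0$ large and $\nu$ bounded.

\subsection{Borel sum of the Voros coefficients}

For $\re c>0$, Binet's formula gives
\[
\cS[e^{\cB(c,s)}]=(2\pi)^{-1/2}\,\Gamma(c\eta+s)\,(c\eta)^{1/2-s-c\eta}e^{c\eta}.
\]
For $\re c<0$ we use \eqref{eq:refl}. From now on, $\cS_\pm$ denotes the sum for $\arg c=\pi/2\pm0$, continued analytically in $\bc$. The reflection formula of the gamma function gives
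\begin{equation}\label{eq:jump}
\cS_+[e^{\cB(c,s)}]=(1-e^{2\pi i(c\eta+s)})\,\cS_-[e^{\cB(c,s)}].
\end{equation}

For an end $*$, let $\hat\Phi_*$ be the primitive of $\eta\hat\Omega\,dz$ whose coefficients have no constant term in their expansions at $*$ in powers of $t$ and $\log t$.

\begin{lemm}\label{lem:end}
The difference $\hat\Phi_\tau-\hat\Phi_*-W_*$ is a convergent series in $\eta^{-1}$, apart from multiples of $\eta$ and $\log\eta$. If $t_0$ lies on a regular trajectory which tends to $*$, then $\hat\Phi_*$ is Borel summable at $t_0$, uniformly for nearby $\bc$.
\end{lemm}

\begin{proof}
By Cauchy's inequality in the proof of Lemma \ref{lem:gev}, applied on discs of radius $\asymp|z|$, we have $w_n\to0$ at $*$ for $n\ge1$. So the limit of $G$ at $*$ is determined by $w_0$ and is holomorphic in $(I,\hbar')$. This proves the first assertion.

Each domain $D_\Sigma$ used in Section \ref{sec:pfsum} contains a sector tending to $*$. On its central ray, Lemma \ref{lem:gev} applies with discs of radius $\asymp1+|z|$. For $N\ge2$ the remainder is integrable along the ray. Hence $\int_*^{t}(\Omega-\Omega_0-\hbar\Omega_1)dz$ is the Borel sum of its expansion; the integrals along the two rays agree by Cauchy's theorem. The terms $\Omega_0,\Omega_1$ are convergent Puiseux series at $*$ with coefficients holomorphic in $(I,\hbar')$, and we integrate them term by term.
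\end{proof}

Suppose now that exactly one of $c_p,c_m,c_\infty,c_0$ is purely imaginary, and call it $c$. We take $\im c>0$; the other case follows from \eqref{eq:refl}. Let $t_0$ lie on a regular trajectory tending to $*$. By Theorem \ref{thm:sum} and Lemma \ref{lem:end}, the only jump in $\lambda_\tau$ comes from $W_*$. Thus
\begin{equation}\label{eq:para}
\cS_+[\lambda_\tau(t,\eta;\alpha,\beta)]=\cS_-[\lambda_\tau(t,\eta;\Xi\alpha,\Xi^{-1}\beta)],\qquad
\Xi=\cS_+[e^{W_*}]/\cS_-[e^{W_*}] .
\end{equation}

\subsection{The triangle-type degeneration}

The triangles of \cite{Iw} are observed for $c=c_p$ and $c=c_m$. Theorem \ref{thm:voros} and \eqref{eq:jump} give the following.

\medskip\noindent
{\bf Connection formula for $c=c_p$ or $c_m$.} {\it Formula \eqref{eq:para} holds with
\[
\Xi=\begin{cases}
1&\text{if $(c,*)=(c_p,\infty_m)$ or $(c_m,\infty_p)$},\\
(1+e^{2\pi i(c\eta-\nu)})^{-1}&\text{if $(c,*)=(c_m,0_{c_0})$},\\
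1+e^{2\pi i(c\eta+\nu)}&\text{otherwise}.
\end{cases}
\]}

For $\beta=0$ these are the formulas derived in \cite{Iw} under a summability assumption.

\subsection{The loop-type degeneration}

Let $c=c_0$ or $c_\infty$, and let $*=0_c$. The trajectories near $*$ are closed, so no regular trajectory tends to $*$. The other three Voros coefficients do not jump, and therefore $\Xi=1$ in every Stokes region.

The closed trajectories fill a punctured disc, the inside of the loop. Let $t_0$ lie in it. Choose a slightly smaller punctured disc $\{\re(z/c)<{\rm const}\}$ which contains $t_0$. For all nearby $\bc$, its universal covering is a half-plane with nearly horizontal boundary, and hence a $1$-strip.

Proposition \ref{prop:nf} gives a solution $\Psi^\circ,\Omega^\circ$ on this half-plane, holomorphic in $\bc$ across $\re c=0$. By uniqueness it is invariant under $z\mapsto z+2\pi ic$, so it is holomorphic at $t=0$. By Lemma \ref{lem:gev} its asymptotic expansion is $\hat\Psi,\hat\Omega$.

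\begin{defi}
The {\it modified sum} $\cS^\circ[\lambda_\tau]$ is obtained by three replacements. We replace $\hat\Psi$ by $\Psi^\circ$. We replace $\hat\Phi_*$ by the primitive of $\eta\Omega^\circ dz$ without constant term at $t=0$. We replace the $t$-independent series $\hat\Phi_\tau-\hat\Phi_*$ by its Borel sum.
\end{defi}

This is an exact solution of $(P_{\rm III'})_{D_6}$. The next proposition compares it with the Borel sum.

\begin{prop}
There is $C>0$ with the following property. If $|\re c|$ is small and nonzero, and the trajectory through $t_0$ is regular, then the modified sums of $\hat\Psi$ and $\hat\Phi_\tau$ differ at $t_0$ from their Borel sums by $O(e^{-C\eta/|\re c|})$ as $\eta\to+\infty$.
\end{prop}

\begin{proof}
The horizontal line through $z(t_0)$ meets the half-plane in a half-line tending to $*$. Let $s$ be the distance from its initial point. Then $s(t_0)\ge2C/|\re c|$ for some $C>0$. Both $w$ and $w^\circ$ are small solutions of \eqref{eq:fix} on the half-line.

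Write \eqref{eq:fix} in integral form there, and measure $w-w^\circ$ in the norm $\|\cdot\|$ with the weight $\min(e^{\eta s/2},N)$. The weight at most doubles the bound \eqref{eq:green}, so the Lipschitz constant is at most $1/2$. The components integrated from $s=0$ acquire boundary terms, whose weighted norm is at most $1/5$. Hence the weighted norm of $w-w^\circ$ is at most $2/5$. Letting $N\to\infty$, we find that $w-w^\circ$ and $\Omega-\Omega^\circ$ are $O(e^{-\eta s/2})$. The two phases differ by $\eta\int_*^{t_0}(\Omega-\Omega^\circ)dz$, which satisfies the same bound.
\end{proof}

Thus the infinitely many Stokes curves which sweep across $t_0$ as $\re c\to0$ contribute terms whose exponential order tends to infinity. The jump which remains is that of $W_*$, and Theorem \ref{thm:voros} and \eqref{eq:jump} determine it.

\medskip\noindent
{\bf Connection formula inside the loop.} {\it For $c=c_0$ or $c_\infty$ we have}
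\[
\cS_+^\circ[\lambda_\tau(t,\eta;\alpha,\beta)]=\cS_-^\circ[\lambda_\tau(t,\eta;\Xi\alpha,\Xi^{-1}\beta)],\qquad
\Xi=\frac{1-e^{2\pi i(c\eta+\nu)}}{(1-e^{2\pi i(c\eta+2\nu)})^4}.
\]

\appendix

\section{Asymptotics of coefficients}\label{app:asym}

We prove Lemma \ref{lem:bound}. For a scale $\ell(t)$, put $\sqrt A=\ell/a$. Define
\[
\gamma(u)=\frac{g(\lambda_0+\ell u)}{g(\lambda_0)},\qquad
{\cal V}(u)=\int_0^u\frac{F(\lambda_0+\ell u')}{\ell\Delta\,\gamma(u')}\,du'
\]
at $\hbar=0$, so that ${\cal V}=u^2/2+O(u^3)$. Apart from the term $\hbar^2$ of $(P_{\rm VI})$, formula \eqref{eq:H} reads
\begin{equation}\label{eq:Hs}
\cH=\tfrac12\gamma(Q/\sqrt A)P^2-A\,{\cal V}(Q/\sqrt A)-\hbar\sqrt A\,\frac{\partial_z\lambda_0}{\ell}P-\hbar\frac{\partial_za}{a}QP .
\end{equation}

\noindent$\bullet$ {\it Ends.} The table lists the branches of $\lambda_0$ and the orders of $\omega$ and $A$. The scale $\ell$ is the power of $t$ which multiplies $q$. The point $t=1$ of $(P_{\rm VI})$ is reduced to $t=0$ by $(\lambda,t)\mapsto(1-\lambda,1-t)$.
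\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c|c|c|c}
J&t\to&\lambda_0&\text{limiting equation}&\omega&A\\ \hline
{\rm I}&\infty&t^{1/2}q&6q^2+1=0&t^{1/4}&t^{5/4}\\
{\rm II}&\infty&t^{1/2}q&2q^3+q=0&t^{1/2}&t^{3/2}\\
D_6&\infty&t^{1/2}q&q^4=1&t^{-1/2}&t^{1/2}\\
D_6&0&q;\ tq&q=c_\infty;\ \ c_0q=1&t^{-1}&1\\
D_7&\infty&t^{2/3}q&2q^3+1=0&t^{-2/3}&t^{1/3}\\
D_7&0&tq&cq=1&t^{-1}&1\\
D_8&\infty&t^{1/2}q&q^2=1&t^{-3/4}&t^{1/4}\\
{\rm IV}&\infty&tq&3q^2+8q+4=0&t&t^2\\
{\rm IV}&\infty&q/t&q^2=c_0^2&t&1\\
{\rm V}&\infty&q&q=-1&1&t\\
{\rm V}&\infty&tq;\ q/t&c_\infty^2q^2=1;\ \ q^2=c_0^2&1&1\\
{\rm V}&0&q;\ 1+tq&c_\infty^2q^2=c_0^2;\ \ c_1q=1&t^{-1}&1\\
{\rm VI}&0&q;\ tq&c_\infty^2(q-1)^2=c_1^2;\ \ c_t^2q^2=c_0^2(q-1)^2&t^{-1}&1\\
{\rm VI}&\infty&q;\ tq&c_1^2q^2=c_0^2(q-1)^2;\ \ c_\infty^2(q-1)^2=c_t^2&t^{-1}&1
\end{array}
\]
By the genericity of $\bc$, each root $q$ is simple and is not a zero of the rescaled $g$. Hence $\gamma$ and ${\cal V}$ converge on a fixed disc. In every case $1\lesssim|A|\lesssim|t\omega|$, and both $\partial_z\lambda_0/\ell$ and $\partial_za/a$ are $O(1/(t\omega))$. With \eqref{eq:Hs}, this proves (i). It also shows that $h\to0$ whenever $A\to\infty$.

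\medskip\noindent$\bullet$ {\it Simple-poles.} The branches missing from the table form one conjugate pair over each of $t=0$ (for III$'$, V, VI) and $t=1,\infty$ (for VI). At $t=0$ put $\xi=\lambda-1$ for $(P_{\rm V})$, and $\xi=\lambda$ otherwise. For $\xi\asymp t^{1/2}$ we have $g\sim2\xi^2/t$ and $F/g\sim k_1/t-k_2/\xi^2$, with $k_1k_2\ne0$. With $\ell=\lambda_0-\lambda_0(\tau)$ we obtain
\[
\gamma\to(1+u)^2,\quad {\cal V}\to\frac{u^2}{2(1+u)},\quad \frac Az\to\frac18,\quad \frac{z\partial_z\ell}{\ell}\to2,\quad \frac{z\partial_za}{a}\to\frac32 .
\]

\noindent$\bullet$ {\it Simple turning points.} For every $J$, a direct computation shows that $gF_{\lambda\lambda}=12F_t$ wherever $F=F_\lambda=0$. For $(P_{\rm VI})$, this follows from the identity
\[
6t(t-1)f_t=\lambda(\lambda-1)(\lambda-t)f_{\lambda\lambda}+3(\lambda^2-2t\lambda+t)f_\lambda ,
\]
where $f$ is the bracket in $F$. With $\ell=\lambda_0-\lambda_0(\tau)$ we get $\ell^2\sim-g\,(t-\tau)/6$ and $z\sim\frac45(t-\tau)\omega$. Hence
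\[
\gamma\to1,\quad {\cal V}\to\frac{u^2}2+\frac{u^3}6,\quad \frac Az\to-\frac5{24},\quad \frac{z\partial_z\ell}{\ell}\to\frac25,\quad \frac{z\partial_za}{a}\to-\frac1{10}.
\]

In the last two cases the limits are independent of $J$ and $\bc$, so (ii) follows from \eqref{eq:Hs}. The term $\hbar^2$ of $(P_{\rm VI})$ contributes $O(\hbar^2r)$ at the ends and $O(\hbar^2|z|^{-1/2}r)$ near $\tau$, and it affects neither assertion. The Birkhoff normal forms of the two limits at $\hbar=0$ begin with $I-I^2/(16A)$ and $I+5I^2/(48A)$. Both equal $I-I^2/(2z)$, so $z\varpi\to-1$.

\section{Homogeneity and B\"acklund transformations}\label{app:back}

The equation $(P_J)$ is invariant under the scaling $(\lambda,t,\bc,\hbar)\mapsto(s^{d_\lambda}\lambda,s^{d_t}t,s\bc,s\hbar)$ with the following degrees.
\[
\begin{array}{c|cccccccc}
J&{\rm I}&{\rm II}&D_6&D_7&D_8&{\rm IV}&{\rm V}&{\rm VI}\\ \hline
d_\lambda&2/5&1/3&1&2&2&1/2&0&0\\
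d_t&4/5&2/3&2&3&4&1/2&1&0
\end{array}
\]
The quantities $z$ and $I$ have degree $1$, and $\Omega$, $\hat b_e$, $\nu$ have degree $0$. The Euler vector field is $E=d_t\,t\partial_t+\sum c_e\partial_e$.

We use the following facts from \cite{Ok,No,OKSO}. Each $(P_J)$ with parameters has a polynomial Hamiltonian form, whose canonical coordinates are related biholomorphically to $(\lambda,\mu)$ where $g\ne0,\infty$. An extended affine Weyl group acts on it by homogeneous birational canonical transformations, and the translations shift $\eta\bc$ by a lattice of full rank. The poles of the generators, and the locus $g=0,\infty$, lie on divisors $\{\varphi=0\}$ of the following kind. On such a divisor, $\hbar\,d\varphi/dt$ is a non-vanishing function of $t$ times a product of at most two roots. At $\hbar=0$, the roots are proportional to linear forms in $\bc$ with coefficients $0,\pm1$.

At $\hbar=0$ the Hamiltonian vector field vanishes at an equilibrium. By genericity, no equilibrium can therefore lie on one of these divisors. So every generator is holomorphic near the equilibria and maps them to equilibria. A translation thus permutes the finitely many branches of $\lambda_0$, and a suitable power of it fixes each branch. We take for $T_e$ such powers of a basis of the translations. For $(P_{\rm III'})_{D_6}$, the transformations $T_1,T_2$ already fix each branch (\cite[\S4]{Iw}).

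\section{The connection maps of the models}\label{app:PI}

The Stokes multipliers $s_j$ ($j\in{\mathbb Z}/5$) of $\lambda''=6\lambda^2+t$ are entire first integrals. They satisfy $s_j=i(1+s_{j+2}s_{j+3})$, and they are permuted cyclically by $(\lambda,t)\mapsto(e^{2\pi i/5}\lambda,e^{4\pi i/5}t)$. Real solutions have $s_2=-\bar s_3$. Kapaev \cite{Ka} (see also \cite[\S1]{LLLZ}) proved that a real solution with $1+s_2s_3=e^{-2\pi n}$, $n>0$, satisfies
\begin{gather*}
\lambda=-\sqrt{-t/6}+\sqrt{2n}\,(-24t)^{-1/8}\cos\vartheta+O(|t|^{-5/8})\qquad(t\to-\infty),\\
\vartheta=\tfrac45\,24^{1/4}(-t)^{5/4}-n\log\bigl(2^{19/4}3^{5/4}(-t)^{5/4}\bigr)-\arg s_3-\tfrac\pi4-\arg\Gamma(-in).
\end{gather*}

The negative axis is the ray $Z=\frac45i\,24^{1/4}(-t)^{5/4}$ in $U_+$, and there $a=e^{\pi i/4}(-24t)^{-1/8}$. For these solutions $Q$ is bounded on the ray, and by the differential equation so is $P$. They therefore lie in the image of $\Psi_+$ when $R$ and $|Z|$ are large. By \eqref{eq:match},
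\[
x-y=\alpha e^{Z}(60Z)^{-\nu}-\beta e^{-Z}(60Z)^{\nu}+o(1).
\]
Kapaev's formula gives $x-y=2e^{-\pi i/4}\sqrt n\cos\vartheta+o(1)$. We compare the two, using $2^{19/4}3^{5/4}(-t)^{5/4}=60|Z|$ and $|s_3\Gamma(in)|^2=2\pi e^{-\pi n}/n$. We find $\nu=in$ and
\begin{equation}\label{eq:s}
s_0=ie^{2\pi i\nu},\qquad s_2=\frac{\sqrt{2\pi}\,\alpha}{\Gamma(1+\nu)},\qquad s_3=\frac{i\sqrt{2\pi}\,e^{\pi i\nu}\beta}{\Gamma(1-\nu)} .
\end{equation}
The real solutions form a totally real surface, so these identities hold for complex $(\alpha,\beta)$ too.

The rotation above multiplies $Z$ by $e^{\pi i}$ and sends $(x,y)$ to $\pm i(y,x)$. By uniqueness it carries $\Psi_-$ to $\Psi_+$, up to a gauge transformation which tends to the identity. The rotated solution therefore has constants $\nu^{\rm rot}=-\tilde\nu$ and $\beta^{\rm rot}=\pm ie^{\pi i\tilde\nu}\tilde\alpha$. By \eqref{eq:s}, for some $j$ we have
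\[
s_{j}=\pm\frac{\sqrt{2\pi}\,\tilde\alpha}{\Gamma(1+\tilde\nu)},\qquad s_{j+2}=ie^{-2\pi i\tilde\nu}.
\]
Let $\alpha\to0$ with a generic $\nu$ fixed. Then $s_2$ is the only multiplier which tends to $0$, and $\tilde\alpha/\alpha\to1$ by \eqref{eq:shape}. So $j=2$ and the sign is $+$. The relation $s_2=i(1+s_4s_0)$ now gives \eqref{eq:conn}.

For $(P_{\rm III'})_{D_8}$, the exact solution $\lambda=t^{1/2}$ corresponds to the origin on both sides. The linearized equation along it is the modified Bessel equation of order $0$ in $Z$. Its Stokes multiplier is not zero, so the connection map is not the identity.

\end{document}
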